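# Point Identification and Estimation of a Sparse Network Formation Game with Clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the formation of a directed network under complete information when one large network is observed. Individuals meet a few strangers, can be introduced to the strangers' contacts, and have arbitrary preferences over the part of the network that they reach along outgoing links. Equilibrium networks have bounded out-degrees and nonvanishing clustering. Neither the strength of the externalities nor equilibrium selection is restricted. We show that the shares of network types in every equilibrium approximately solve one polynomial fixed-point equation, and that every solution is attained by approximate equilibria. The utility function is then nonparametrically point identified by a Legendre transform. A two-step estimator that solves a concave program converges at rate $\sqrt{\log n/n}$, simultaneously over all equilibria. For almost all primitives the rate is $n^{-1/2}$ and the number of equilibria is bounded in probability. Consistency extends to continuous characteristics and to externalities of unbounded range.

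**Keywords:** network formation, sparse networks, clustering, multiple equilibria, point identification, Legendre transform

## 1 Introduction

Most social and economic networks are sparse and clustered: an individual has few links, and many of them close triangles. A leading explanation is that the value of a link depends on other links. Such externalities are hard to measure from one network, because they create many equilibria and make distant links dependent.

One response is to assume private shocks (Leung, 2015). Ridder and Sheng (2020) take this route, and allow a preference for friends in common, so that each individual chooses a whole portfolio of links. Their theory requires a dense network and a symmetric equilibrium selected independently of the shocks.

Under complete information, the literature mostly derives bounds or restricts dependence. Bounds are obtained by de Paula, Richards-Shubik and Tamer (2018), Sheng (2020), and Gao and Li (2026). The limit theorems of Leung (2019) and Leung and Moon (2026) require weak interactions and decentralized selection. Gao, Li and Xu (2026) add fixed effects and give conditions for point identification, drawing on such limit theorems to recover their moments from one network. Closest in spirit to our approach, Menzel (2026) characterizes the limits of sparse pairwise stable networks by aggregate equilibrium conditions, which are set-valued in general. We know of no earlier model in which a sparse, clustered network point identifies preferences at an explicit rate when neither the strength of the externalities nor selection is restricted.

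In this paper we show that this is possible when externalities run one way, meaning that an individual cares about whom she reaches and how those people are linked. This is the structure of the one-way flow model of Bala and Goyal (2000). It covers friends of friends and both nonseparable terms of Ridder and Sheng, including the outward support that they find significant in favor exchange. Opportunities to link come from strangers and introductions, as in Jackson and Rogers (2007), but here all links are chosen simultaneously and optimally.

We have three main results. First, we characterize the limits of the game exactly: they are the distributions of network types that reproduce themselves when a newcomer optimizes against independent draws from them. Second, each such distribution determines the utility of every network type that occurs in large networks. Third, a concave two-step estimator converges at the parametric rate, up to a factor $\sqrt{\log n}$ that generically disappears. It does not require computing an equilibrium.

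The difficulty is that strong interactions percolate. An individual's shocks can then affect much of the population, including the people she meets, and the selection rule may depend on all shocks. Arguments based on correlation decay or contraction, such as those of Fraiman, Lin and Olvera-Cravioto (2020), do not apply. We instead encode equilibria as solutions of a finite-state system, and count the solutions whose shares violate the fixed-point equation.

The multinomial formula behind the count is known for random Boolean networks (Samuelsson and Troein, 2003; Marcus, Turner, Bunin and Derrida, 2026). In effect it turns the network game into an aggregative game of the kind studied by Menzel (2016). The limiting equation is a recursive distributional equation (Aldous and Bandyopadhyay, 2005). Its inversion follows Hotz and Miller (1993) and Chiong, Galichon and Shum (2016).

The one-way structure is a real restriction. It excludes mutual consent, inward support and tastes for realized popularity, which several of the papers above allow. We show that a taste for popularity can produce exponentially many equilibria.

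Section 2 sets up the game, and Section 3 characterizes its equilibria. Section 4 treats identification and estimation. Section 5 considers more general preferences, and Section 6 concludes. Proofs are collected in the Appendix.

## 2 Model

There are $n$ individuals. Individual $i$ has an observed characteristic $X_i$ and unobserved link costs $\epsilon_{ij}$. A network is a binary matrix $G$ with zero diagonal, and $i$ chooses its row $G_i$.

**Meetings.** Fix $K\ge1$. Individual $i$ meets $M_{i1},\dots,M_{iK}$. A link from $i$ to someone she meets is *direct*. Any other link $ij$ is *introduced* if, for some $k$, both $ik$ and $kj$ are direct links of $G$. A row is *feasible*, given the other rows, if all its links are direct or introduced. A network is feasible if all its rows are. Out-degrees are then at most $D=K+K^2$. The researcher observes $G$ and $X$, but not the meetings.

**Utility.** Fix $r\ge1$. The *type* $t_i(G)$ is the isomorphism class of the subnetwork induced by the individuals whom $i$ reaches along at most $r$ links, rooted at $i$ and marked with characteristics. This is a directed version of the network types of de Paula et al. (2018). Utility is
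$$U_i(G)=u(t_i(G))-\sum_{j\ne i}G_{ij}\epsilon_{ij}.\tag{2.1}$$
The function $u$ is arbitrary, except that it is *normalized* to zero on types without links.

**Example 2.1.** With $r=2$ we may take
$$u(t_i(G))=\sum_jG_{ij}\Big(c(X_i,X_j)+\beta\sum_{k\ne i}G_{jk}+\gamma\sum_kG_{ik}G_{kj}\Big).\tag{2.2}$$
The three terms are the dyadic, out-degree and outward support effects of Ridder and Sheng, without division by $n$.

**Information.** Characteristics, meetings and costs are common knowledge.

**Assumption 1.** (i) All $X_i$, $M_{ik}$ and $\epsilon_{ij}$ are independent. (ii) $M_{ik}$ is uniform on $\{1,\dots,n\}$. (iii) $\epsilon_{ij}$ has law $F$, with finite mean and a continuous, strictly positive density bounded by $\bar f$. The researcher knows $K$ and $F$.

**Assumption 2.** $X_i$ has law $\pi$, with positive mass at each point of a finite set $\mathcal X$.

**Equilibrium.** A feasible network is an *$(h,\eta)$-equilibrium* if at most $h$ individuals can gain more than $\eta$ by switching to another feasible row. A *Nash equilibrium* is a $(0,0)$-equilibrium. Our bounds hold for all equilibria at once, so we need no selection mechanism. A maximum over an empty set of equilibria is zero; existence is treated in Theorem 3.2 and Remark 3.1.

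The model allows very strong interactions. For $K=2$, we can choose $u$ so that, with probability near one, an individual links to both people she meets if exactly one of them has links, and to nobody otherwise. One changed decision then reverses almost two others on average.

## 3 Optimal Link Choices and Equilibrium Shares

**Portfolios and states.** A *word* is a finite sequence from $\{1,\dots,K\}$. Following meetings along a word $w$ leads from $i$ to an individual $i\cdot w$, where $i\cdot\emptyset=i$ and $i\cdot(wk)=M_{i\cdot w,k}$. Put $R=2r$ and $m=R+2$, and let $L$ be the number of words of length at most $m$. Call $i$ *tree-like* if the individuals $i\cdot w$, $|w|\le m$, are distinct. The number $N_n$ of individuals who are not tree-like has mean at most $L^2$ (Lemma A.1).

A *portfolio* is a set $a$ of words of length one or two such that $kl\in a$ implies $k\in a$. A *state* is an array $s=(x_w,a_w)_{|w|\le R}$ of characteristics and portfolios such that, for $|w|<R$, $kl\in a_w$ implies $l\in a_{wk}$. Let $\mathcal S$ be the set of states and $S=|\mathcal S|$.

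A state defines a network on words, in which $w$ links to $wv$ for each $v\in a_w$. Let $\tau(s)$ be the type of its root, and put $\mathcal T=\tau(\mathcal S)$. Only individuals who are not tree-like can have a type outside $\mathcal T$, so the object of interest is $u$ on $\mathcal T$. We write $\hat\mu$ for the empirical distribution of types. In it, an individual whose type is outside $\mathcal T$ keeps her characteristic and is counted as having no links.

For a feasible network $G$, define
$$a_j(G)=\{k:G_{j,j\cdot k}=1\}\cup\{kl:G_{j,j\cdot k}=G_{j\cdot k,j\cdot kl}=G_{j,j\cdot kl}=1\}$$
and $s_i(G)=(X_{i\cdot w},a_{i\cdot w}(G))_{|w|\le R}$. This is a state for every $i$, tree-like or not.

Let $[x,a;s_1,\dots,s_K]$ be the array with root entry $(x,a)$ whose $k$th branch is $s_k$ truncated to depth $R-1$. Call $a$ *available* if this array is a state. By construction,
$$s_i(G)=[X_i,a_i(G);s_{i\cdot1}(G),\dots,s_{i\cdot K}(G)].\tag{3.1}$$
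Given costs $\xi=(\xi_w)_{|w|=1,2}$, define the payoff of an available portfolio as
$$u\big(\tau[x,a;s_1,\dots,s_K]\big)-\sum_{w\in a}\xi_w.\tag{3.2}$$

**Lemma 3.1.** *Under Assumptions 1–2, one can construct variables $\xi_{iw}$, i.i.d. with law $F$ and independent of $(X,M)$, with the following properties.*

*(i) If $G$ is feasible and $i$ is tree-like, then $t_i(G)=\tau(s_i(G))$. Her feasible rows correspond one-to-one to her available portfolios, and their utilities are given by (3.2) with $x=X_i$, $\xi=\xi_i$ and $s_k=s_{i\cdot k}(G)$.*

*(ii) Given $(X,M,\epsilon)$, the variables $\xi_{iw}$ of individuals who are not tree-like are still i.i.d. with law $F$.*

*Proof.* In Appendix A.2. ∎

Let $\psi(x,\xi;s_1,\dots,s_K)$ be the state produced by the maximizer of (3.2), which is almost surely unique. At every tree-like $i$, the states of a Nash equilibrium satisfy
$$s_i=\psi(X_i,\xi_i;s_{M_{i1}},\dots,s_{M_{iK}}).\tag{3.3}$$
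Let $\Psi(\nu)$ be the law of $\psi(x,\xi;s_1,\dots,s_K)$ when its arguments are independent, with $x\sim\pi$, $\xi_w\sim F$ and $s_k\sim\nu$.

**A newcomer's problem.** The same choice can be stated in terms of observable types. A newcomer with characteristic $x\sim\pi$ faces $K$ disjoint rooted networks, drawn independently from a distribution $\mu$ on $\mathcal T$. She may link to any of the roots, and to the direct contacts of those roots to which she links. Direct contacts can be read from a type: they are the root's out-neighbors to whom no other out-neighbor links. She draws i.i.d. costs and maximizes (2.1).

Let $W(u,\pi,\mu)$ be her expected maximal utility, and $P(u,\pi,\mu)$ the law of her resulting type. At the true primitives, write
$$\Phi(\mu)=P(u,\pi,\mu),\qquad\mathcal M=\{\mu:\mu=\Phi(\mu)\}.$$
The map $\Phi$ is polynomial, and $\mathcal M$ is nonempty by Brouwer's theorem.

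**Equilibrium shares.** The newcomer's costs are independent of the types she meets. In an equilibrium they need not be. We recover independence by fixing a profile of states before the meetings are drawn. Let $\mathrm{Mult}_p(\nu)$ be the probability that $n$ independent draws from $p$ have empirical distribution $\nu$.

**Lemma 3.2.** *Let $Z(\nu)$ be the number of profiles in $\mathcal S^n$ that have empirical distribution $\nu$ and satisfy (3.3) for all $i$. Then $\mathbb EZ(\nu)=\mathrm{Mult}_{\Psi(\nu)}(\nu)$.*

*Proof.* Fix a profile with empirical distribution $\nu$. The variables $s_{M_{ik}}$ are i.i.d. with law $\nu$. The $n$ equations are therefore independent events, and the $i$th has probability $\Psi(\nu)(s_i)$. Sum their product over profiles. ∎

This expectation is exponentially small unless $\nu$ is close to $\Psi(\nu)$, and there are only polynomially many $\nu$. A version of the count that tolerates errors gives our first theorem. Throughout, $\|\cdot\|$ is the $\ell^1$ norm.

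**Theorem 3.1 (Equilibrium shares).** *Let Assumptions 1–2 hold. Fix $\alpha\in(0,1)$, $\eta\ge0$, and integers $h\ge0$, $b\ge1$ with $\ell=h+b\le n$. Put*
$$\Delta=4^D\bar f\eta+\frac{\ell}{n}\log\frac{enS}{\ell}+\frac{S\log(n+1)+\log(1/\alpha)}{n}.$$
*With probability at least $1-\alpha-\Pr(N_n>b)$, every $(h,\eta)$-equilibrium satisfies*
$$\|\hat\mu-\Phi(\hat\mu)\|\le4\sqrt\Delta+2(K+1)b/n.\tag{3.4}$$

*Proof.* In Appendix A.2. ∎

The bound does not depend on $u$. Among other things, it implies that equilibria are clustered.

**Corollary 3.1.** *There is $c>0$ with the following property. If $h_n/n\to0$ and $\eta_n\to0$, then with probability tending to one every $(h_n,\eta_n)$-equilibrium has $\min_{t\in\mathcal T}\hat\mu_t\ge c$ and*
$$\sum_{i,k,j}G_{ik}G_{kj}G_{ij}\ \ge\ \frac{c}{D^2}\sum_{i,k,j}G_{ik}G_{kj}.$$

*Proof.* In Appendix A.2. ∎

Theorem 3.1 has a converse, which holds even for unstable fixed points.

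**Theorem 3.2 (Attainability).** *Let Assumptions 1–2 hold and let $\mu^*\in\mathcal M$. There is $C<\infty$ such that:*

*(i) For large $n$, with probability at least $n^{-C}$ there is a Nash equilibrium with $\|\hat\mu-\mu^*\|\le C/n$.*

*(ii) With probability tending to one, there is a $(\sqrt n\log^Cn,\,0)$-equilibrium with $\|\hat\mu-\mu^*\|\le n^{-1/2}\log^Cn$.*

*Proof.* In Appendix A.2. ∎

Thus $\mathcal M$ is exactly the set of limiting shares of $(o(n),o(1))$-equilibria. Evaluated at new primitives, it is also the sharp set of counterfactual predictions for those shares.

Call $(\pi,u)$ *regular* if $I-\nabla\Phi(\mu^*)$ is nonsingular on the tangent space of the simplex at every $\mu^*\in\mathcal M$. Regularity permits several fixed points and arbitrarily large derivatives. Proposition 4.1 shows that it is generic.

**Theorem 3.3 (Regular games).** *Let Assumptions 1–2 hold and let $(\pi,u)$ be regular. Then $\mathcal M$ is finite, the number of Nash equilibria is $O_p(1)$, and the maximum of $\mathrm{dist}(\hat\mu,\mathcal M)$ over Nash equilibria is $O_p(n^{-1/2})$.*

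*Proof.* In Appendix A.2. ∎

**Remark 3.1.** The proofs of Theorems 3.1 and 3.3 use optimality only for tree-like individuals. In Example 2.1 with $\beta\ge0$ and any $\gamma$, there is always a feasible network in which all of them optimize. To see this, map a profile of portfolios to the profile of largest maximizers of
$$\sum_{w\in a}\big(c(X_i,X_{i\cdot w})+\beta|a_{i\cdot w}|+\gamma1\{|w|=2\}-\xi_{iw}\big)$$
over portfolios $a$ such that $kl\in a$ implies $l\in a_{i\cdot k}$. The objective is modular with increasing coefficients, and the constraint set is a lattice that increases in the strong set order. The map is therefore monotone and has a fixed point by Tarski's theorem. Linking each $i$ to every $i\cdot w\ne i$ with $w\in a_i$ gives the required network.

## 4 Estimation

**Identification.** The surplus $W$ is an expected maximum of affine functions of $u$, with an almost surely unique maximizer. It is therefore convex in $u$, with gradient $P$. The next lemma quantifies its curvature. The constant does not depend on the number of types, a fact that we use in Section 5.

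**Lemma 4.1.** *For each $B>0$ there is $c_2>0$, depending only on $(B,K,F)$, such that all normalized $u,v\in[-B,B]^{\mathcal T}$ and all $\pi,\mu$ satisfy*
$$(v-u)'\big(P(v,\pi,\mu)-P(u,\pi,\mu)\big)\ge c_2\sum_tP_t(u,\pi,\mu)(v_t-u_t)^2.$$

*Proof.* In Appendix A.3. ∎

**Theorem 4.1 (Identification).** *Let Assumptions 1–2 hold and let $\mu\in\mathcal M$. Then $\pi$ is the law of the root's characteristic under $\mu$, and $u$ is the unique maximizer of*
$$v'\mu-W(v,\pi,\mu)$$
*over normalized $v\in\mathbb R^{\mathcal T}$.*

*Proof.* In Appendix A.3. ∎

The maximum is the Legendre transform of the surplus. The shares enter twice, as the choices to be explained and as the distribution of opportunities. No exclusion restriction is needed, and the result holds without covariates.

Since shares determine primitives, and both have dimension $|\mathcal T|-1$, we can also argue as in Debreu (1970).

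**Proposition 4.1.** *Lebesgue-almost every $(\pi,u)$, with $u\in\mathbb R^{\mathcal T}$ normalized, is regular.*

*Proof.* In Appendix A.3. ∎

**Assumption 3.** On $\mathcal T$, $u=H\theta_0$, where $\theta_0$ lies in a compact convex set $\Theta$. The known matrix $H$ has full column rank, and its rows for types without links are zero.

Taking the columns of $H$ to be type indicators leaves $u$ unrestricted. Example 2.1 also satisfies the rank condition: a single link, a two-step path and a transitive triple determine $c$, $\beta$ and $\gamma$ in turn.

**First step.** Compute the type shares $\hat\mu$ and the empirical distribution $\hat\pi$ of the characteristics.

**Second step.** Solve the concave program
$$\hat\theta\in\arg\max_{\theta\in\Theta}\ \big\{\theta'H'\hat\mu-W(H\theta,\hat\pi,\hat\mu)\big\}.\tag{4.1}$$
The surplus can be simulated by drawing $K$ individuals from the data and solving the newcomer's problem, whose size does not depend on $n$.

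**Asymptotic analysis.**

**Theorem 4.2 (Rate of convergence).** *Under Assumptions 1–3 there is $C<\infty$, independent of $n$ and $\theta_0$, such that every network satisfies*
$$\|\hat\theta-\theta_0\|\le C\|\hat\mu-\Phi(\hat\mu)\|.\tag{4.2}$$
*Let $E_n$ be the maximum of $\|\hat\theta-\theta_0\|$ over all Nash equilibria. Then:*

*(i) $E_n=O_p(\sqrt{\log n/n})$, uniformly in $\theta_0\in\Theta$.*

*(ii) $E_n=O_p(n^{-1/2})$ if $(\pi,u)$ is regular.*

*(iii) Conditional on the existence of a Nash equilibrium, $E_n=O_p(n^{-1/2}\log^{r+3}n)$.*

*(iv) If $h_n/n\to0$ and $\eta_n\to0$, the maximum of $\|\hat\theta-\theta_0\|$ over all $(h_n,\eta_n)$-equilibria is $o_p(1)$.*

*Proof.* In Appendix A.3. ∎

Parts (iii) and (iv) cover preferences for which exact equilibria may fail to exist. With logistic or normal costs, the rate $n^{-1/2}$ cannot be improved in general. Adding $\delta$ times the out-degree to $u$ is equivalent to shifting by $\delta$ the at most $nD$ costs that can matter, and a shift of size $o(n^{-1/2})$ is undetectable.

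**Remark 4.1 (Inference).** Let $z_n$ be the right side of (3.4) with $h=\eta=0$ and $b=\lceil L^2/\alpha\rceil\le n$. Define
$$\mathcal C_n=\{\theta\in\Theta:\|\hat\mu-P(H\theta,\hat\pi,\hat\mu)\|\le2z_n\}.$$
Taking marginals gives $\|\hat\pi-\pi\|\le\|\hat\mu-\Phi(\hat\mu)\|$. Hence, with probability at least $1-2\alpha$, $\mathcal C_n$ contains $\theta_0$ at every Nash equilibrium. Applying (4.2) with each point of $\mathcal C_n$ in place of $\theta_0$ shows that its diameter is $O_p(\sqrt{\log n/n})$. We do not claim asymptotic normality, since the selection rule may pick the equilibrium with the largest estimation error.

## 5 Extensions

### 5.1 Unbounded Range and Continuous Characteristics

Let the $X_i$ be i.i.d. in any measurable space, and replace $u(t_i(G))$ in (2.1) by a general function $V_i(G,X)$. Take nested finite partitions $\mathcal P_1,\mathcal P_2,\dots$ of the space of characteristics into cells of positive probability. The *level-$r$ type* $t_i^r(G)$ is the type of radius $r$ with characteristics replaced by their cells in $\mathcal P_r$. Write $S_r$ and $\mathcal T_r$ for the corresponding $S$ and $\mathcal T$.

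**Assumption 4.** There are a known $B$, numbers $\eta_r\to0$ and normalized functions $u_r$ with $|u_r|\le B$ such that $|V_i(G,X)-u_r(t_i^r(G))|\le\eta_r$ whenever all out-degrees are at most $D$.

**Example 5.1.** In the one-way flow model with decay,
$$V_i=\sum_{j\ne i}\delta^{d(i,j)}v(X_i,X_j)-c\sum_jG_{ij},$$
where $d$ is directed distance. Assumption 4 holds if $0<\delta<1/D$ and $v$ is continuous on a compact metric space, however large $v$ is.

Choose $r_n\to\infty$ with $S_{r_n}\le\sqrt n$. At level $r_n$, let $\hat u$ maximize $v'\hat\mu-W(v,\hat\pi,\hat\mu)$ over normalized $v$ with $\|v\|_\infty\le B$. Let $\hat V_i$ be the value of $\hat u$ at the type under which $i$ is counted.

**Theorem 5.1.** *Under Assumptions 1 and 4, uniformly over Nash equilibria,*
$$\frac1n\sum_i\big(\hat V_i-V_i(G,X)\big)^2=o_p(1).$$
*Moreover, for each fixed $r$ and $t\in\mathcal T_r$, the average of $\hat V_i$ over individuals of level-$r$ type $t$ is within $\eta_r+o_p(1)$ of $u_r(t)$.*

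*Proof.* In Appendix A.4. ∎

### 5.2 Popularity

Some departures from one-way externalities are already covered. If individuals value a recipient's expected in-degree, and their beliefs are a fixed function of her type, the effect is part of $u$. If utility contains an arbitrary extra term bounded by $\eta$, every Nash equilibrium is a $(0,2\eta)$-equilibrium of our game. By (3.4) and (4.2), the estimation error is then at most $C\sqrt\eta+o_p(1)$.

However, even a small taste for realized popularity changes the equilibrium set completely.

**Proposition 5.1.** *Let Assumption 1 hold with $K=1$. For $\beta>0$, let*
$$U_i(G)=\sum_jG_{ij}\big(\beta\,1\{G_{kj}=1\text{ for some }k\ne i\}-\epsilon_{ij}\big).$$
*There is $c>0$ such that, with probability tending to one, the game has at least $2^{cn}$ Nash equilibria, and their average out-degrees are $2/n$-dense in an interval of length $c$.*

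*Proof.* In Appendix A.4. ∎

## 6 Conclusion

When externalities run along outgoing links, one sparse and clustered network reveals the utility function, however strong the externalities are and however the equilibrium is selected. Generically, only finitely many limiting distributions of types are possible, and each leads back to the same preferences.

Several questions remain. Our constants grow quickly with $K$ and $r$, so the confidence set in Remark 4.1 will be very conservative at realistic sample sizes. We have also taken the meeting technology and the cost distribution as known. Finally, Section 3 does not require the characteristics to be observed. It therefore reduces identification with finitely many latent classes to a finite-dimensional problem, which we have not solved.

## A Appendix

**Notation.** The letters $c$ and $C$ denote positive constants that do not depend on $n$. We write $\tau\nu$ for the image of $\nu$ under $\tau$, and $\mathrm{KL}$ for relative entropy. We use three standard facts.

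**(F1)** On $S$ points there are at most $(n+1)^S$ empirical distributions, and
$$(n+1)^{-S}e^{-n\mathrm{KL}(\nu\|p)}\le\mathrm{Mult}_p(\nu)\le e^{-n\mathrm{KL}(\nu\|p)}\le e^{-n\|\nu-p\|^2/2}$$
(Cover and Thomas, 2006, Chapter 11). If the coordinates of $\nu$ are bounded away from zero, Stirling's formula improves the upper bounds by a factor $Cn^{-(S-1)/2}$.

**(F2)** In a product of $n$ probability spaces, the Hamming distance to an event $E$ exceeds $z+\sqrt{(n/2)\log(1/\Pr E)}$ with probability at most $e^{-2z^2/n}$ (Boucheron, Lugosi and Massart, 2013, Chapter 7).

**(F3)** Consider finitely many events $A$ determined by independent variables. Suppose that, for each event, the events sharing a variable with it, itself included, have total probability at most $1/4$. Then none occurs with probability at least $\prod_A(1-2\Pr A)$. This is the local lemma (Alon and Spencer, 2016, Lemma 5.1.1) with weights $2\Pr A$.

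### A.1 Auxiliary Lemmas

**Lemma A.1.** *(i) $\mathbb EN_n\le L^2$.*

*(ii) For every $A$, the following hold with probability $1-O(n^{-A})$: $N_n\le\log^{m+3}n$, and each $j$ has the form $i\cdot w$, $|w|\le m$, for at most $\log^{m+1}n$ individuals $i$.*

*(iii) Suppose only that the $M_{ik}$ are independent and that $\Pr(M_{ik}=j)\le\kappa/n$. Then $\Pr(N_n=0)\ge c$ for large $n$, where $c>0$ and the threshold for $n$ depend only on $(\kappa,K,m)$.*

*Proof.* (i) Reveal the $i\cdot w$ in order of length. Until the first repetition each is a fresh uniform draw, so a repetition has probability at most $L^2/n$.

For the other parts, define a *pattern* as a nonempty set of $p\le2m$ statements $M_{jk}=j'$, with distinct pairs $(j,k)$, that involves at most $p$ individuals. If $i$ is not tree-like, two distinct words lead from $i$ to the same individual. The meetings along them form a connected multigraph that is not a tree, and hence a pattern. Every individual in it has the form $i\cdot w$ with $|w|\le m$.

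There are at most $Cn^p$ patterns of size $p$, and at most $Cn^{p-1}$ involve a given individual. Each holds with probability at most $(\kappa/n)^p$. So all patterns have total probability at most $C$, and those sharing an individual with a given pattern have total probability at most $C/n$. Now (F3) gives (iii).

For (ii), a given individual is met more than $\log n$ times with probability at most $(eK/\log n)^{\log n}$. A union bound gives the second claim. Patterns on disjoint sets of individuals are independent, so $k=\lceil\log n\rceil$ disjoint patterns occur with probability at most $C^k/k!$. Otherwise, a maximal disjoint family of occurring patterns covers at most $2m\log n$ individuals. Every $i$ who is not tree-like reaches one of them by a word of length at most $m$. Hence $N_n\le2m\log^{m+2}n$. ∎

**Lemma A.2.** *Let $|u|\le B$ on $\mathcal T$.*

*(i) $\tau\Psi(\nu)=\Phi(\tau\nu)$, and both $\Psi$ and $\Phi$ are $K$-Lipschitz. In particular, $\|\nu-\Psi^j(\nu)\|\le jK^j\|\nu-\Psi(\nu)\|$, and likewise for $\Phi$.*

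*(ii) Every available portfolio maximizes (3.2) with probability at least some $q=q(B,K,F)>0$. Every coordinate of $\Psi^m(\nu)$ and of $\Phi^m(\mu)$ is at least $c_1=(q\min_x\pi_x)^L$.*

*(iii) There is a $K^m$-Lipschitz map $\Gamma$ such that $\Psi^m(\nu)=\Gamma(\tau\nu)$.*

*Proof.* (i) The chooser enters branch $k$ only at its root or at a direct contact of that root. Everyone she reaches in that branch within $r$ links therefore lies within $r$ links of its root. So $\tau(s_1),\dots,\tau(s_K)$ determine her options and the resulting types, up to a relabeling of her i.i.d. costs. This is the newcomer's problem. The Lipschitz bounds follow from $\|\nu^{\otimes K}-\tilde\nu^{\otimes K}\|\le K\|\nu-\tilde\nu\|$.

(ii) Portfolio $a$ is optimal if $\xi_w<-2B$ for $w\in a$ and $\xi_w>2B$ for $w\notin a$. This gives $q$.

To generate $\Psi^m(\nu)$, attach independent states with law $\nu$ to the words of length $m$. Then let the words of lengths $m-1,\dots,0$ choose in turn, with fresh characteristics and costs. A given state $(x_w,a_w)$ results if each word of length $R+1$ chooses $\{1,\dots,K\}$, and each shorter word $w$ draws $x_w$ and chooses $a_w$. Each of these portfolios is available in its turn, which gives the bound $c_1$. The bound for $\Phi^m$ follows from (i), because $\tau$ is onto.

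(iii) In the same construction, a path from a chooser enters the network attached to a word $z$ of length $m$ only at $z$ or at a direct contact of $z$. As in (i), all options and payoffs depend on the attached states only through their types, up to a relabeling of costs. Thus $\tau\nu$ determines the joint law of the choosers' characteristics and of the links among words of length at most $m$. These determine all entries at depth at most $m-2=R$. Coupling the $K^m$ attached types gives the Lipschitz bound. ∎

### A.2 Proofs in Section 3

**Proof of Lemma 3.1.** Draw all the $\xi_{iw}$ independently of $(X,M)$. For tree-like $i$, set $\epsilon_{i,i\cdot w}=\xi_{iw}$, and draw all other costs afresh. Given $(X,M)$ the costs are i.i.d. with law $F$, and (ii) holds.

In a feasible network, the links of any $j$ go exactly to the individuals $j\cdot v$ with $v\in a_j(G)$. Let $i$ be tree-like. She may link to any $i\cdot k$. She may link to $i\cdot kl$ exactly when she links to $i\cdot k$ and $l\in a_{i\cdot k}(G)$. Her feasible rows therefore correspond to her available portfolios.

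Suppose that she chooses $a$, and consider the network of the state $[X_i,a;s_{i\cdot1}(G),\dots,s_{i\cdot K}(G)]$. The map $w\mapsto i\cdot w$ is injective on words of length at most $R+2$. For $|w|\le R$, it carries the outgoing links of $w$ onto those of $i\cdot w$. All words within $r$ links of the root have length at most $R$, so the two types agree. Her total cost is $\sum_{w\in a}\xi_{iw}$. ∎

**Proof of Theorem 3.1.** Let $\psi_\eta$ be the set of states produced by available portfolios whose payoff (3.2) is within $\eta$ of the maximum. There are at most $2^D$ portfolios, and the difference between the payoffs of two of them has density at most $\bar f$. Hence $\mathbb E|\psi_\eta|\le1+4^D\bar f\eta$.

Put $\rho=\ell/(nS)$ and $\delta=4^D\bar f\eta+\ell/n\le\Delta$. With the arguments drawn as in the definition of $\Psi(\nu)$, define
$$Q_\nu(s)=\Pr(s\in\psi_\eta)+\rho.$$
Then $Q_\nu\ge\Psi(\nu)$, and $Q_\nu$ has total mass between $1$ and $1+\delta$. Its normalization $\bar Q_\nu$ therefore satisfies
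$$\|\bar Q_\nu-\Psi(\nu)\|\le\min\{2,2\delta\}\le2\sqrt\Delta.\tag{A.1}$$

Fix a profile with empirical distribution $\nu$. Let $Y$ count the $i$ for which $s_i\notin\psi_\eta(X_i,\xi_i;s_{M_{i1}},\dots,s_{M_{iK}})$. These events are independent, as in Lemma 3.2. Thus
$$\Pr(Y\le\ell)\le\rho^{-\ell}\,\mathbb E\rho^Y\le\rho^{-\ell}\prod_iQ_\nu(s_i).$$
Summing over profiles with empirical distribution $\nu$ gives at most $\rho^{-\ell}e^{n\delta}\mathrm{Mult}_{\bar Q_\nu}(\nu)$. By (F1), the probability that some profile has both $Y\le\ell$ and $\|\nu-\bar Q_\nu\|^2>2\Delta$ is at most
$$(n+1)^S\rho^{-\ell}e^{n\delta-n\Delta}=\alpha.$$

Suppose that this event fails and that $N_n\le b$. By Lemma 3.1 and (3.1), the state profile of any $(h,\eta)$-equilibrium has $Y\le\ell$. By (A.1), its empirical distribution $\hat\nu$ satisfies
$$\|\hat\nu-\Psi(\hat\nu)\|\le(\sqrt2+2)\sqrt\Delta\le4\sqrt\Delta.\tag{A.2}$$
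Finally, $\|\hat\mu-\tau\hat\nu\|\le2b/n$, and Lemma A.2(i) gives (3.4). ∎

**Proof of Corollary 3.1.** Theorem 3.1, with $b=\lceil\sqrt n\rceil$ and $\alpha=1/n$, gives $\|\hat\mu-\Phi(\hat\mu)\|=o_p(1)$ uniformly over these equilibria. By Lemma A.2, $\min_t\hat\mu_t\ge c_1/2$ with probability tending to one. Some type has an introduced link at its root, so there are at least $c_1n/2$ transitive triples. There are at most $nD^2$ two-step paths. ∎

**Proof of Theorem 3.2.** We combine a weak second-moment bound with concentration, as in Frieze (1990).

(i) Let $\nu^*=\Gamma(\mu^*)$, and take any $\nu$ with $\tau\nu=\mu^*$. By Lemma A.2,
$$\Psi(\nu^*)=\Psi^m(\Psi(\nu))=\Gamma(\Phi(\mu^*))=\nu^*,\qquad\tau\nu^*=\mu^*,\qquad\min_s\nu^*_s\ge c_1.$$
Choose an empirical distribution $\nu_n$ within $S/n$ of $\nu^*$. Then $\|\nu_n-\Psi(\nu_n)\|=O(1/n)$. The coordinates of both distributions are bounded away from zero, so $\mathrm{KL}(\nu_n\|\Psi(\nu_n))=O(n^{-2})$. Lemma 3.2 and (F1) give $\mathbb EZ(\nu_n)\ge c(n+1)^{-S}$.

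Fix a profile with empirical distribution $\nu_n$. Whether it solves (3.3) depends only on $X$, $\xi$ and the values $s_{M_{ik}}$. Given these, the $M_{ik}$ are independent, and each is uniform on a set of at least $c_1n/2$ individuals. By Lemma A.1(iii), $Z^*=Z(\nu_n)1\{N_n=0\}$ also has mean at least $c(n+1)^{-S}$.

An ordered pair of solutions of (3.3) is a solution of a system of the same form on $\mathcal S^2$. The proof of Lemma 3.2 applies to that system and gives $\mathbb E(Z^*)^2\le(n+1)^{S^2}$. Hence
$$\Pr(Z^*>0)\ge(\mathbb EZ^*)^2/\mathbb E(Z^*)^2\ge n^{-C}.$$

On this event take a solution with distribution $\nu_n$, and let $(X_i,a_i)$ be the root entry of $s_i$. By induction on $|w|$, the entry of $s_i$ at $w$ is $(X_{i\cdot w},a_{i\cdot w})$. Link each $i$ to $i\cdot w$ for $w\in a_i$. Since everyone is tree-like, this network $G$ is feasible and has $s_i(G)=s_i$. By Lemma 3.1 it is a Nash equilibrium with $\hat\mu=\tau\nu_n$.

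(ii) The triples $(X_i,M_i,\epsilon_i)$ are independent across $i$. By (i) and (F2), with probability tending to one we can change them on a set $J$ of at most $C\sqrt{n\log n}$ individuals so that the modified game has an equilibrium $G'$ as in (i).

Delete from $G'$ all links formed by members of $J$, and then all links that are infeasible under the true meetings. The second step removes no direct link, so the resulting network $G$ is feasible. Moreover, $G_i=G_i'$ unless $i$ belongs to $J$ or meets a member of $J$.

If no $i\cdot w$ with $|w|\le m$ lies in $J$, then $i$ has the same options, payoffs and type in both games, so her row is optimal. By Lemma A.1(ii), with probability tending to one this covers all but $|J|\log^{m+1}n$ individuals. ∎

**Proof of Theorem 3.3.** Regular fixed points are isolated, so the compact set $\mathcal M$ is finite. Taylor expansion near $\mathcal M$, and compactness away from it, give $\mathrm{dist}(\mu,\mathcal M)\le C\|\mu-\Phi(\mu)\|$ for all $\mu$. Put $d(\nu)=\mathrm{dist}(\nu,\Gamma(\mathcal M))$. By Lemma A.2,
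$$d(\nu)\le\|\nu-\Psi^m(\nu)\|+K^m\mathrm{dist}(\tau\nu,\mathcal M)\le C\|\nu-\Psi(\nu)\|.$$

If $d(\nu)\le c_1/2$, all coordinates of $\nu$ are at least $c_1/2$. Lemma 3.2 and (F1) then give $\mathbb EZ(\nu)\le Cn^{-(S-1)/2}e^{-cnd(\nu)^2}$. Otherwise $\mathbb EZ(\nu)\le e^{-cn}$. The empirical distributions lie on a lattice of mesh $1/n$ and dimension $S-1$, and $\Gamma(\mathcal M)$ is finite. Summing these bounds gives, for each $z\ge0$,
$$\sum_{\nu:\,d(\nu)\ge z/\sqrt n}\mathbb EZ(\nu)\le Ce^{-cz^2}+o(1).\tag{A.3}$$

Now condition on $(X,M,\epsilon)$. Distinct Nash equilibria have distinct state profiles, and each such profile satisfies (3.3) at all tree-like individuals. By (3.1) and Lemmas 3.1(ii) and A.2(ii), it satisfies the remaining equations with conditional probability at least $q^{N_n}$. Therefore
$$\mathbb E\Big[1\{N_n\le b\}\cdot\#\{\text{Nash equilibria with }d(\hat\nu)\ge z/\sqrt n\}\Big]\le q^{-b}\big(Ce^{-cz^2}+o(1)\big).$$
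Since $\Pr(N_n>b)\le L^2/b$, taking $z=0$ bounds the number of equilibria in probability. Taking first $b$ and then $z$ large shows that $d(\hat\nu)=O_p(n^{-1/2})$, uniformly over equilibria. Finally, $\tau\Gamma(\mathcal M)=\mathcal M$, so $\mathrm{dist}(\hat\mu,\mathcal M)\le d(\hat\nu)+2N_n/n$. ∎

### A.3 Proofs in Section 4

**Proof of Lemma 4.1.** Condition on the newcomer's characteristic and the $K$ types she meets. For an available portfolio $a$, let $u_a$ and $v_a$ be the utilities of the resulting type, and put $g_a=v_a-u_a$. Let $a(u)$ and $a(v)$ be the optimal portfolios under the same costs. Adding their optimality inequalities gives $g_{a(v)}-g_{a(u)}\ge0$. The unconditional mean of this difference is the left side of the lemma.

Let $a$ and $a'=a\cup\{w\}$ be available, with $w\notin a$. Consider the event that:

- all costs in $a$ are below $-5B$;
- all costs outside $a'$ exceed $5B$;
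- $\xi_w$ lies strictly between $u_{a'}-u_a$ and $v_{a'}-v_a$.

On this event $|\xi_w|\le2B$. Every portfolio other than $a$ and $a'$ is then worse than $a$ under both utilities, since it loses more than $5B$ and gains at most $4B$. One utility selects $a$ and the other selects $a'$, so $g_{a(v)}-g_{a(u)}=|g_{a'}-g_a|$.

The density is bounded below on $[-2B,2B]$, so the event has probability at least $c|g_{a'}-g_a|$, where $c=c(B,K,F)$. The conditional mean of the difference is thus at least $c(g_{a'}-g_a)^2$.

Any available portfolio can be built from the empty one in at most $D$ such steps, by adding direct links first. Also $g_\emptyset=0$. The conditional mean is therefore at least $cD^{-2}\max_ag_a^2\ge cD^{-2}g_{a(u)}^2$. Take expectations. ∎

**Proof of Theorem 4.1.** Under $P(u,\pi,\mu)=\mu$, the root's characteristic has law $\pi$. The objective is concave and its gradient $\mu-P(v,\pi,\mu)$ vanishes at $v=u$, so $u$ is a maximizer. Any other maximizer $v$ satisfies $(v-u)'(P(v,\pi,\mu)-\mu)=0$. Since $\mu=\Phi^m(\mu)$ has full support, Lemma 4.1 forces $v=u$. ∎

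**Proof of Proposition 4.1.** Write $\vartheta=(\pi,u)$, and $\Phi_\vartheta$ for the corresponding map. It suffices to treat each compact set $O_B=\{\|u\|_\infty\le B,\ \min_x\pi_x\ge1/B\}$, $B=1,2,\dots$

Let $\vartheta,\tilde\vartheta\in O_B$, let $\tilde\mu$ be a fixed point for $\tilde\vartheta$, and put $\varepsilon=\|\tilde\mu-\Phi_\vartheta(\tilde\mu)\|$. Taking marginals gives $\|\tilde\pi-\pi\|\le\varepsilon$, so
$$\|P(\tilde u,\tilde\pi,\tilde\mu)-P(u,\tilde\pi,\tilde\mu)\|\le2\varepsilon.$$
Since $\min_t\tilde\mu_t\ge c_1$, Lemma 4.1 yields $c_1c_2\|\tilde u-u\|_\infty\le2\varepsilon$. Hence
$$\|\tilde\vartheta-\vartheta\|\le C\|\tilde\mu-\Phi_\vartheta(\tilde\mu)\|.\tag{A.4}$$

Let $\mathcal E$ be the compact set of distributions that are fixed points for some $\vartheta\in O_B$. By (A.4) and Lemma A.2(i), the map $\mu\mapsto\vartheta(\mu)$ is well defined and Lipschitz on $\mathcal E$. Extend it to a Lipschitz map between the two ambient affine spaces, both of dimension $|\mathcal T|-1$.

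Call $\mu^*\in\mathcal E$ *good* if it is a density point of $\mathcal E$ at which the extension has a nonsingular derivative. The image of the other points of $\mathcal E$ is null, by the Lebesgue density theorem, Rademacher's theorem and the area formula (Evans and Gariepy, 2015, Chapters 1 and 3). So for almost every $\vartheta\in O_B$, all fixed points are good.

Let $\mu^*$ be good and $\vartheta=\vartheta(\mu^*)$. As $\mu\to\mu^*$ within $\mathcal E$, (A.4) gives
$$c\|\mu-\mu^*\|\le\|\vartheta(\mu)-\vartheta\|\le C\big\|(I-\nabla\Phi_\vartheta(\mu^*))(\mu-\mu^*)\big\|+o(\|\mu-\mu^*\|).$$
At a density point, every tangent direction is a limit of directions $(\mu-\mu^*)/\|\mu-\mu^*\|$ with $\mu\in\mathcal E$. Thus $I-\nabla\Phi_\vartheta(\mu^*)$ is nonsingular. ∎

**Proof of Theorem 4.2.** Put $\varepsilon=\|\hat\mu-\Phi(\hat\mu)\|$, $\hat u=H\hat\theta$ and $p=P(u,\hat\pi,\hat\mu)$. Since $\|\hat\pi-\pi\|\le\varepsilon$, we have $\|\hat\mu-p\|\le2\varepsilon$. Optimality over the convex set $\Theta$ gives $(\hat u-u)'(\hat\mu-P(\hat u,\hat\pi,\hat\mu))\ge0$. With Lemma 4.1, this yields
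$$c_2\sum_tp_t(\hat u_t-u_t)^2\le(\hat u-u)'(\hat\mu-p)\le2\varepsilon\|\hat u-u\|_\infty.\tag{A.5}$$

By Lemma A.2, $\min_tp_t\ge c_1-(mK^m+2)\varepsilon$. If this is at least $c_1/2$, then (A.5) and the rank condition give (4.2). Otherwise $\varepsilon$ is bounded away from zero, and (4.2) holds because $\Theta$ is bounded.

Part (i) follows from Theorem 3.1 with fixed small $\alpha$ and fixed large $b$. Part (ii) follows from Theorem 3.3, since $\varepsilon\le(K+1)\mathrm{dist}(\hat\mu,\mathcal M)$. For (iv), take $b=\lceil\sqrt n\rceil$ and $\alpha=1/n$.

For (iii), an equilibrium exists with probability at least $n^{-A}$ for some $A$, by Theorem 3.2. Take $\alpha=n^{-A-1}$ and $b=\lceil\log^{m+3}n\rceil$. By Lemma A.1(ii), (3.4) fails with conditional probability $O(1/n)$. Its right side is $O(n^{-1/2}\log^{r+3}n)$. ∎

### A.4 Proofs in Section 5

**Proof of Theorem 5.1.** Every Nash equilibrium is a $(0,2\eta_{r_n})$-equilibrium of the game with utility $u_{r_n}$ and discretized characteristics. Counting the states whose portfolios are all $\emptyset$ or $\{1\}$ gives $L\le3K^2\log_2S_{r_n}$. Hence $\mathbb EN_n=O(\log^2n)$.

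Apply Theorem 3.1 with $b=\lceil\sqrt n\rceil$ and $\alpha=1/n$. Then $\Delta\to0$. By (3.4) and (A.2), both $\varepsilon=\|\hat\mu-\Phi(\hat\mu)\|$ and $\|\hat\nu-\Psi(\hat\nu)\|$ are $o_p(1)$, uniformly over equilibria.

Inequality (A.5) holds with $u=u_{r_n}$ and a constant $c_2$ that does not depend on $n$. Replacing $p$ by $\hat\mu$ in it gives
$$\sum_t\hat\mu_t\big(\hat u(t)-u_{r_n}(t)\big)^2\le(4B/c_2+8B^2)\varepsilon.$$
Assumption 4 and $N_n/n=o_p(1)$ now give the first claim.

Fix $r$ and put $j=2r+2$. Apply the argument of Lemma A.2(ii) to entries of depth at most $2r$ and cells of $\mathcal P_r$. It shows that $\Psi^j(\hat\nu)$ gives each level-$r$ type a probability bounded below independently of $n$. Since $\|\hat\nu-\Psi^j(\hat\nu)\|=o_p(1)$, the share of each such type is bounded away from zero with probability tending to one. The second claim follows from the first, the Cauchy–Schwarz inequality and Assumption 4. ∎

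**Proof of Proposition 5.1.** Each individual's options form a chain: no link, a direct link, or a direct and an introduced link. Both the chain and the marginal utilities increase with the links of others. Largest best responses are therefore monotone, and Tarski's theorem gives an equilibrium.

Call $j$ a *switch* if:

- exactly two individuals $i,i'$ meet $j$, and nobody meets either of them;
- $\epsilon_{ij},\epsilon_{i'j}\in(0,\beta)$;
- $\epsilon_{i,j\cdot1},\epsilon_{i',j\cdot1}>\beta$.

The probability that $j$ is a switch has a positive limit. Changing one individual's meeting and costs changes the number of switches by at most five. By the bounded differences inequality, there are at least $cn$ switches with probability tending to one.

At a switch, neither $i$ nor $i'$ ever wants an introduced link, and each wants to link to $j$ exactly when the other does. Nobody else can link to $j$ or receive an introduction from $i$ or $i'$. In any equilibrium, the links $ij$ and $i'j$ can therefore be added or removed together without affecting anyone else's options or payoffs. Doing so independently at each switch proves both claims. ∎
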